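\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Endomorphisms of compact abelian groups]{The isomorphism problem for endomorphisms\\ of compact abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surjective endomorphism of a compact abelian group preserves Haar measure, and the ergodic ones which are invertible are classified up to measurable isomorphism by their entropy. We classify all the ergodic endomorphisms of finite entropy, invertible or not. Each is isomorphic to the product of a two-sided Bernoulli shift, a one-sided Bernoulli shift and a core whose group structure is determined by its measurable dynamics. The entropy, the degree and the algebraic conjugacy class of the core form a complete set of invariants. The main tool is a theorem of exact-overlaps type for random digit expansions in an arbitrary local field.
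\end{abstract}

\maketitle

\section{Introduction}

Endomorphisms of compact groups are among the oldest examples of measure-preserving transformations, and a basic problem is to decide when two of them are isomorphic. For ergodic automorphisms the answer has been known since the 1970s. They are isomorphic to Bernoulli shifts \cite{kat,lind1,mt}, and so by Ornstein's theorem \cite{orn} they remember only their entropy (see \cite{msw} for a survey). Non-invertible transformations are harder to classify \cite{rok,pw,amt}, and the published results about group endomorphisms concentrate on recognising the one-sided Bernoulli shifts. Wilson found Bernoulli generators for certain endomorphisms of solenoids \cite{wil}, and it follows from work of Mihailescu that a toral endomorphism is one-sided Bernoulli exactly when it is expanding (see \cite{mih1,mih2} and the recent account in \cite{leu}). Here we solve the isomorphism problem for the ergodic endomorphisms of finite entropy of all compact metrisable abelian groups.

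The map $x\mapsto 6x$ shows what to expect. On the circle it is a one-sided Bernoulli shift, and on the dual of $\Z[1/6]$ it is a two-sided one. In both cases the measurable dynamics has forgotten the group. On the dual of $\Z[1/2]$ the map is three-to-one and also contracts a $2$-adic direction, and it turns out that every measurable map which commutes with it is affine. We show that in general an endomorphism is built from one piece of each of these three kinds.

To state the theorem we need some terminology. A \emph{system} is a compact metrisable abelian group $X$ together with a continuous surjective endomorphism, which we always denote by $T$. We write $h(X)$ for the entropy of $T$ with respect to Haar measure, and $\deg X:=|\ker T|$ for its degree. A \emph{subsystem} is a closed subgroup $Y$ such that $TY=Y$. One such is
\[
X_e:=\overline{\textstyle\bigcup_{n}\ker T^n},
\]
and $T$ is exact in the sense of Rokhlin \cite{rok} if and only if $X_e=X$. Two systems are \emph{isomorphic} if they are isomorphic as measure-preserving transformations, and \emph{algebraically conjugate} if there is an isomorphism of topological groups which intertwines the endomorphisms.

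\begin{thm}\label{main}
Suppose that $X$ is an ergodic system of finite entropy.

\smallskip
\textnormal{(a)} Among the exact subsystems $Y$ of $X$ which satisfy $h(Y)=\log\deg Y$ there is a largest one $X_b$. We call $X_c:=X_e/X_b$ the \emph{core} of $X$.

\smallskip
\textnormal{(b)} The system $X$ is isomorphic to the product of a (possibly trivial) two-sided Bernoulli shift, the uniform one-sided Bernoulli shift on $\deg X_b$ symbols, and $X_c$.

\smallskip
\textnormal{(c)} Every measurable equivariant map from an exact system into $X_c$ is almost everywhere the sum of a constant and a continuous homomorphism.

\smallskip
\textnormal{(d)} An ergodic system $X'$ is isomorphic to $X$ if and only if $h(X')=h(X)$, $\deg X'=\deg X$, and $X'_c$ is algebraically conjugate to $X_c$.
\end{thm}

We do not assume that $X$ is connected, or that its dual is finitely generated, and this makes the classification much richer than the one for automorphisms. For example, the doubling maps $x\mapsto 2x$ on two-dimensional solenoids include continuum many isomorphism classes with entropy $\log 4$ and degree $2$, and no real-valued Borel invariant separates them (Example~\ref{doubling}).

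We fix our conventions in \S\ref{sec-not}. In \S\ref{sec-steer} we study the systems in which every point has a backward orbit that stays close to $0$ most of the time. They are one-sided Bernoulli, and they split off as direct factors. In \S\ref{sec-coord} we show that every other exact system of finite entropy has a quotient on which the past of a point is recorded by a digit expansion $\sum_j\lambda^j\xi_j$ in a local field. Then in \S\ref{sec-digits} we prove that such an expansion loses no entropy, beyond what is lost through exact coincidences, provided the entropy of the digits is small. This implies that small equivariant maps into a core cannot depend on an exact variable, and in \S\ref{sec-rigid} we deduce part~(c). We assemble the proof of Theorem~\ref{main} in \S\ref{sec-class}.

The result of \S\ref{sec-digits} belongs to the line of work started by Hochman's theorem on self-similar measures \cite{hoc}. Over $\R$, Jordan and Rapaport \cite{jr} allowed stationary digits under a separation hypothesis, and Rapaport \cite{rap} removed the separation hypothesis for independent digits and algebraic contractions without exact overlaps. We have to allow dependent digits, exact overlaps, digit sets with no separation property, and $p$-adic fields and fields of positive characteristic. On the other hand we only need small entropy, and there a direct argument is available. Isomorphism rigidity is familiar for algebraic actions of $\Z^d$ with $d\geq 2$ \cite{ks,kks}, but our systems have a single generator and the proof is different. It uses a path of small perturbations, in the manner of Popa's deformation arguments \cite{pop}.

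We finish in \S\ref{sec-ex} by working out what the theorem says about some solenoids and totally disconnected groups.

\section{Notation and conventions}\label{sec-not}

\subsection{Systems}
We write $K_n(X)$ for $\ker T^n$. A \emph{quotient} of $X$ is its image under a continuous equivariant homomorphism. The dual group $M$ of $X$ is a $\Z[t]$-module in which $t$ acts by the dual of $T$, and quotients of $X$ correspond to submodules of $M$. The system is exact if and only if $\bigcap_nt^nM=0$. Quotients of exact systems are exact, and a nonzero exact system has degree at least $2$. The subsystem $X_e$ is exact and contains every exact subsystem, $T$ induces an automorphism of $X/X_e$, and $X/X_e$ is the tail factor of $X$. If $Y$ is a subsystem, then $\deg X=\deg Y\cdot\deg(X/Y)$.

A \emph{backward orbit} of $x$ is a sequence $(x_j)_{j\geq0}$ such that $x_0=x$ and $Tx_j=x_{j-1}$. The backward orbits form a compact group $\widetilde X$ on which $T$ acts as an automorphism, and this is the natural extension of $X$. Since $h(X)$ is also the topological entropy \cite{bow}, it cannot increase when we pass to a subsystem or a quotient. We always have $\log\deg X\leq h(X)$, so systems of finite entropy have finite degree.

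We choose a translation-invariant metric on $X$ which is bounded by $1$, and write $|x|$ for the distance from $x$ to $0$. If $p$ is a continuous homomorphism, then for each $\epsilon>0$ there exists $C$ such that
\begin{equation}\label{uc}
|p(x)|\leq\epsilon+C|x|\ \text{ for all $x$.}
\end{equation}
For a measurable map $u$ from a probability space to $X$ we set $\|u\|:=\int|u|$. This gives a complete metric for convergence in measure.

\subsection{Local fields}
We give $\R$ and $\C$ their usual absolute values, and the other local fields an ultrametric one. Suppose that $F$ is a local field and that $\lambda\in F$ satisfies $0<|\lambda|<1$, and write $r_m:=|\lambda|^m$. We use at most four \emph{grids}. Each is a sequence $(\PP_m)_{m\geq0}$ of successively finer partitions of $F$, and they have the following properties.
\begin{itemize}
\item[(G1)] The atoms of $\PP_m$ have diameter at most $r_m$, and the number of them which meet a ball of radius $cr_m$ is bounded in terms of $c$.
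\smallskip
\item[(G2)] Two points at distance at most $r_m/12$ lie in the same atom of $\PP_m$ for at least one grid.
\end{itemize}
If $F$ is non-archimedean, we use one grid, in which the atoms of $\PP_m$ are the closed balls of radius $r_m$. If $F=\R^k$ with $k=1$ or $2$, we use the dyadic cubes whose side lies in $(r_m/4,r_m/2]$, translated by a fixed vector in $\{0,1/3\}^k$. We write $\PP_m(w)$ for the atom containing $w$.

\subsection{Information}
We write $H$ for Shannon entropy and $I$ for mutual information, and use natural logarithms. The distance between two probability measures is the total variation distance $\sup_E|\mu(E)-\nu(E)|$. Pinsker's inequality says that twice its square is at most their relative entropy.

\subsection{Results from the literature}
We use the following four theorems.
\begin{itemize}
\item[(R1)] (Lind \cite{lind1}, Miles and Thomas \cite{mt}.) Every ergodic automorphism of a compact metrisable abelian group is isomorphic to a two-sided Bernoulli shift, possibly of infinite entropy.
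\smallskip
\item[(R2)] (Lind \cite{lind2}.) If $T$ is an ergodic automorphism of such a group $Y$, $S$ is an invertible ergodic transformation of a non-atomic Lebesgue space $\Omega$, and $c:\Omega\to Y$ is measurable, then there is a measurable $u:\Omega\to Y$ such that $u\circ S-Tu=c$.
\smallskip
\item[(R3)] (Hoffman and Rudolph \cite{hr}.) Suppose that a measure-preserving map of a compact metric space is $N$-to-one, that the preimages of a point are equally likely, and that the entropy is $\log N$. If the identity function is tree very weak Bernoulli, then the map is isomorphic to the uniform one-sided Bernoulli shift on $N$ symbols. This condition holds in particular if there are $\epsilon_n\to0$ such that any two preimage trees of depth $n$ can be matched by a tree isomorphism which moves points by at most $\epsilon_n$ on average, each level having the same total weight.
\smallskip
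\item[(R4)] (Misiurewicz \cite{mis}.) If a system has finite entropy, then entropy is a weak* upper semicontinuous function on its invariant probability measures.
\end{itemize}

\section{Steerable systems}\label{sec-steer}

We say that a system $Y$ of finite entropy is \emph{steerable} if
\[
\sup_{y\in Y}\,\min\Big\{\sum_{j=1}^n|y_j|:(y_j)\text{ is a backward orbit of }y\Big\}=o(n).
\]
By \eqref{uc}, this property is independent of the metric and passes to quotients.

\begin{prop}\label{steer}
Suppose that $Y$ is a steerable subsystem of a system $X$ of finite entropy.

\smallskip
\textnormal{(a)} The system $Y$ is exact, satisfies $h(Y)=\log\deg Y$, and is isomorphic to the uniform one-sided Bernoulli shift on $\deg Y$ symbols.

\smallskip
\textnormal{(b)} If $X/Y$ is steerable, then so is $X$.

\smallskip
\textnormal{(c)} If $X$ is exact, then $X$ is isomorphic to $(X/Y)\times Y$.
\end{prop}

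For (b) and (c) we need to be able to steer in the presence of errors, without knowing the errors in advance.

\begin{lemma}\label{track}
Suppose that $Y$ is steerable and $\epsilon>0$. Then there are a constant $C\geq1$ and Borel maps $u_j:Y^j\to Y$ with the following property. For every sequence $(c_j)_{j\geq1}$ in $Y$, the points $u_0:=0$ and $u_j:=u_j(c_1,\dots,c_j)$ satisfy $Tu_j=u_{j-1}-c_j$ and
\[
\sum_{j=1}^n|u_j|\leq\epsilon n+C+C\sum_{j=1}^n|c_j|\ \text{ for all $n$.}
\]
\end{lemma}

\begin{proof}
Choose $k$ such that every $y$ has a backward orbit with $\sum_{j=1}^k|y_j|\leq\epsilon k/2$. Since $T$ is finite-to-one, we can take $y_1,\dots,y_k$ to be Borel functions of $y$. Since $T$ is open, it has a Borel section $s$ such that $s(0)=0$ and $s$ is continuous at $0$.

We define the $u_j$ in blocks of length $k$. Suppose that $u_i$ has been defined and that $k$ divides $i$. Let $(y_j)$ be the chosen backward orbit of $u_i$, and for $1\leq j\leq k$ set
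\[
e_0:=0,\qquad e_j:=s(e_{j-1}-c_{i+j}),\qquad u_{i+j}:=y_j+e_j.
\]
Then the recursion holds. There exists $\eta>0$ such that, if all the $|c_{i+j}|$ in the block are less than $\eta$, then all the $|e_j|$ are at most $\epsilon/2$. So in every case
\[
\sum_{j=1}^k|u_{i+j}|\leq\epsilon k+\frac k\eta\sum_{j=1}^k|c_{i+j}|.
\]
An incomplete block contributes at most $k$, and the result follows.
\end{proof}

The next lemma is a version of (R2) for a non-invertible base. As in Lind's work, we solve the equation by successive approximation.

\begin{lemma}\label{split}
Suppose that $Y$ is steerable, and that $S$ is an ergodic measure-preserving transformation of a non-atomic Lebesgue space $(\Omega,\mu)$. Then for every measurable $c:\Omega\to Y$ there is a measurable $u:\Omega\to Y$ such that $u\circ S-Tu=c$.
\end{lemma}

\begin{proof}
We write $\partial u:=u\circ S-Tu$. Fix $\epsilon>0$, take $C$ and $u_j$ from Lemma~\ref{track}, and let $E$ be a set of positive measure. For $\omega\in\Omega$, let $j\geq0$ be the smallest integer such that $S^j\omega\in E$, and define
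\[
u(\omega):=u_j\big(c(S^{j-1}\omega),\dots,c(S\omega),c(\omega)\big).
\]
Then $\partial u=c$ off $E$. We cut the natural extension of $\Omega$ into orbit segments which run backwards from one visit to $E$ until just before the next. Applying Lemma~\ref{track} on each segment and integrating over $E$ gives
\begin{equation}\label{approx}
\|u\|\leq\epsilon+C\mu(E)+C\|c\|\quad\text{and}\quad\|c-\partial u\|\leq\mu(E).
\end{equation}

Now let $C_k$ be the constant for $\epsilon=2^{-k}$, and set $c^0:=c$. Given $c^k$, we use \eqref{approx} with $\epsilon=2^{-k}$ and $\mu(E)\leq2^{-k-1}/\max\{C_k,C_{k+1}\}$ to get $u^k$, and set $c^{k+1}:=c^k-\partial u^k$. For $k\geq1$ we then have $\|c^k\|\leq2^{-k}/C_k$ and $\|u^k\|\leq3\cdot2^{-k}$. Thus $\sum_ku^k$ converges in measure, and its sum $u$ satisfies $\partial u=c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{steer}]
The quotient $Y/Y_e$ is steerable and invertible, so on it $n^{-1}\sum_{j=1}^n|T^{-j}y|\to0$ uniformly. Integrating against Haar measure shows that $Y/Y_e=0$, so $Y$ is exact.

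Next take a finite partition of $Y$ whose atoms have null boundaries. For each $y$ we choose $w$ such that $T^nw=T^ny$ and $\sum_{j<n}|T^jw|=o(n)$, and then $k:=y-w$ belongs to $K_n(Y)$. For any $\epsilon>0$, the points $T^jy$ and $T^jk$ lie in the same atom unless $|T^jw|\geq\epsilon$ or $T^jy$ is within $\epsilon$ of another atom. So the expected number of places in which the $n$-names of $y$ and $k$ differ is $o(n)$. By Fano's inequality, the $n$-name of $y$ has entropy at most $\log|K_n(Y)|+o(n)$. There are such partitions of arbitrarily small diameter, and hence $h(Y)=\log\deg Y$.

If $(w_j)$ is a backward orbit of $y'-y$, then the translations by $w_j$ carry $T^{-j}\{y\}$ onto $T^{-j}\{y'\}$ and form an isomorphism of preimage trees. So (R3) applies, and we have proved (a).

For (b), take $x\in X$. Lifting a good backward orbit of $x+Y$ gives $v_0=x,v_1,\dots,v_n$ such that $c_j:=Tv_j-v_{j-1}$ belongs to $Y$ and $\sum_j|v_j|=o(n)$. By \eqref{uc} we also have $\sum_j|c_j|=o(n)$, uniformly in $x$. With $u_j$ as in Lemma~\ref{track}, the points $u_j+v_j$ begin a backward orbit of $x$, and $\sum_j|u_j+v_j|\leq\epsilon n+o(n)$. Since $\epsilon$ is arbitrary, $X$ is steerable.

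For (c), we may suppose that $X/Y\not=0$, and then it is ergodic and non-atomic. A Borel section identifies $X$ with $(X/Y)\times Y$, and $T$ with a map of the form $(\omega,y)\mapsto(T\omega,Ty+c(\omega))$. If $u$ is as in Lemma~\ref{split}, then $(\omega,y)\mapsto(\omega,y-u(\omega))$ is an isomorphism onto the direct product.
\end{proof}

\begin{cor}\label{radical}
Every system $X$ of finite entropy has a largest steerable subsystem $Y$, and $X/Y$ has no nonzero steerable subsystem.
\end{cor}

\begin{proof}
Let $Y$ be a steerable subsystem of maximal degree. If $Y'$ is another steerable subsystem, then $Y+Y'$ is a quotient of $Y\times Y'$, and hence is steerable. So $(Y+Y')/Y$ is exact and has degree $1$, and $Y'\subset Y$. The last assertion follows from Proposition~\ref{steer}(b).
\end{proof}

\section{Stable coordinates}\label{sec-coord}

We call $(F,\lambda)$ an \emph{admissible pair} if $F$ is a local field, $\lambda\in F$ satisfies $0<|\lambda|<1$, and either $F$ has positive characteristic or $\lambda$ is algebraic over $\Q$. A \emph{stable coordinate of type $(F,\lambda)$} on a system $Y$ is a bounded Borel function $\zeta:Y\to F$ such that
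\begin{itemize}
\item[(S1)] $\xi:=\zeta\circ T-\lambda\zeta$ takes finitely many values,
\smallskip
\item[(S2)] there exists $n_0$ such that $y-y'\in K_{n_0}(Y)$ whenever $\zeta(y)=\zeta(y')$ and $y-y'\in\bigcup_nK_n(Y)$, and
\smallskip
\item[(S3)] $\zeta$ carries Haar measure to an absolutely continuous measure on $F$.
\end{itemize}
Notice that (S3) forces $Y\not=0$. If $(y_j)$ is a backward orbit and $\xi_j:=\xi(y_{j+1})$, then
\begin{equation}\label{expansion}
\zeta(y_0)=\sum_{j=0}^{n-1}\lambda^j\xi_j+\lambda^n\zeta(y_n)=\sum_{j=0}^\infty\lambda^j\xi_j.
\end{equation}

\begin{prop}\label{coord}
Suppose that $X$ is an exact system of finite entropy. Then there is a finite set of admissible pairs with the following property: every exact subsystem of $X$ which is not steerable has a quotient with a stable coordinate whose type is in this set.
\end{prop}

We first deal with systems which are annihilated by a prime element of $\Z[t]$, that is, by a prime number or a primitive irreducible polynomial. The facts about adeles which we use are in \cite{weil}.

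\begin{lemma}\label{prime}
Let $q\not=\pm t$ be a prime element of $\Z[t]$, let $k$ be the field of fractions of $R:=\Z[t]/(q)$, and let $\lambda$ be the image of $t$ in the global field $k$. Suppose that $Y$ is an exact system of finite entropy which is not steerable, and that $q(T)Y=0$. Then there are a place $v$ of $k$ with $|\lambda|_v<1$ and a quotient of $Y$ which has a stable coordinate of type $(k_v,\lambda)$.
\end{lemma}

\begin{proof}
The dual $M$ of $Y$ is an $R$-module, and by exactness it has no nonzero finite submodule. The proper quotients of $R$ are finite, so $M$ is torsion-free. It has finite rank $d$, because $R^d\subset M$ implies that $h(Y)\geq d\,h(\widehat R)\geq d\log2$.

Let $\Sigma$ be the set of places $v$ which are archimedean or satisfy $|\lambda|_v>1$. The ring $\OO$ of $\Sigma$-integers is the integral closure of $R$, and there is a nonzero $r\in R$ such that $r\OO\subset R$. Since $r\OO M\subset M\subset\OO M$, each of $Y$ and the dual of $\OO M$ is a quotient of the other. So we may suppose that $M$ is an $\OO$-module and that $\OO^d\subset M\subset k^d$.

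For $v\notin\Sigma$ we let $M_v$ be the closure of $M$ in $k_v^d$, and for $v\in\Sigma$ we set $M_v:=k_v^d$. Then $k^d/M=\bigoplus_vk_v^d/M_v$. We identify the adele group $\A^d$ with its dual using a nontrivial character of $\A/k$. Let $D_v\subset k_v^d$ be the annihilator of $M_v$, which is zero for $v\in\Sigma$ and a compact $\OO_v$-module otherwise. Then $D:=\prod_vD_v$ is a compact subgroup of $\A^d$, and
\[
Y=\A^d/(k^d+D),
\]
with $T$ acting as multiplication by $\lambda$.

We claim that there is a place $v$ such that $|\lambda|_v<1$ and $D_v$ does not span $k_v^d$. Suppose not. Then the places with $|\lambda|_v<1$ are non-archimedean, and $D_v$ is open for each of them. Take a small neighbourhood $V$ of $0$ in $\A^d$ which is a product of balls, and let $U$ be its image in $Y$. Every point of $U$ has a representative $a\in V$ which vanishes at these places, and then $\lambda^{-1}a\in V$. Thus $U\subset TU$. By exactness there exists $n$ such that $U+K_n(Y)=Y$, and then $T^nU=Y$. So every point has a backward orbit which stays in $U$ from time $n$ onwards. Since $U$ can be arbitrarily small, $Y$ is steerable, and this contradiction proves the claim.

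For this $v$, duality gives a nonzero vector $\theta$ such that $k_v\theta\subset M_v$. Let $E$ be the smallest subspace of $k^d$ such that $\theta\in E_v:=E\otimes_kk_v$. We have $(M\cap E)_v=M_v\cap E_v$; for $v\notin\Sigma$ this is because $\OO_v$ is flat over $\OO$. So after replacing $M$ by $M\cap E$, which replaces $Y$ by a quotient, we may suppose that the coordinates of $\theta$ are linearly independent over $k$. Then $\pi(a):=a_v\cdot\theta$ defines a continuous surjective homomorphism $\pi:\A^d\to k_v$ which commutes with $\lambda$, vanishes on $D$, and is injective on $k^d$.

We choose a Borel section $s:Y\to\A^d$ with relatively compact range, and set $\zeta:=\pi\circ s$. The elements $s(Ty)-\lambda s(y)$ lie in a compact subset of $k^d+D$. Since $D$ is compact and $k^d$ is discrete, they lie in finitely many cosets of $D$, and we have (S1).

Next suppose that $\zeta(y)=\zeta(y')$ and $T^ny=T^ny'$, and set $a:=s(y)-s(y')$. Then $\lambda^na$ lies in $k^d+D$ and in $\ker\pi$, and hence in $D$. So $a_w\in D_w$ whenever $|\lambda|_w\geq1$. At each of the finitely many remaining places, $a_w$ lies in a fixed bounded subset of the span of $D_w$, and $D_w$ is open in its span. So there exists $n_0$, independent of $y$, $y'$ and $n$, such that $\lambda^{n_0}a\in D$. This gives (S2).

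Finally, if $B\subset k_v$ is a null set, then the preimage of $\zeta^{-1}(B)$ in $\A^d$ is contained in the null set $\pi^{-1}(B+\pi(k^d))$. This gives (S3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coord}]
We first show by induction on $\deg X$ that $g(T)X=0$ for some nonzero $g\in\Z[t]$. Suppose that $X\not=0$. Its dual contains no copy of $\Z[t]$, because the shift on $\T^{\N}$ has infinite entropy. So some nonzero character is annihilated by a prime element $q$, and $q(T)X\not=X$. Both $q(T)X$ and $X/q(T)X$ are quotients of $X$, and hence are exact. Thus $q(T)X$ has smaller degree than $X$, and the inductive hypothesis applies to it.

Write $g=q_1\cdots q_r$ as a product of primes; since $T$ is surjective, we may omit any factors $\pm t$. Suppose that $Y$ is an exact subsystem which is not steerable, and set $Y_i:=(q_1\cdots q_i)(T)Y$. Then $Y=Y_0\supset\cdots\supset Y_r=0$, and by Proposition~\ref{steer}(b) some $Y_{i-1}/Y_i$ is not steerable. This is a quotient of $Y$ which is annihilated by $q_i(T)$, and Lemma~\ref{prime} applies to it. For each $q_i$ there are only finitely many places with $|\lambda|_v<1$.
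\end{proof}

\begin{cor}\label{criterion}
For an exact system $X$ of finite entropy, the following are equivalent: $X$ is steerable; $X$ is isomorphic to a one-sided Bernoulli shift; $h(X)=\log\deg X$.
\end{cor}

\begin{proof}
The first condition implies the second by Proposition~\ref{steer}(a). The preimages of a point of $X$ are equally likely, so a Bernoulli shift which is isomorphic to $X$ is uniform, and the second condition implies the third.

Now suppose that $X$ is not steerable, and let $p$ be a quotient map onto a system with a stable coordinate $\zeta$. Let $(x_j)$ be a Haar-random backward orbit in $X$, and set $Z:=\zeta(p(x_0))$. Choose a finite-valued Borel function $\kappa$ on $X$ which is injective on the fibres of $T$, and consider the name $\Xi_n:=\big(\xi(p(x_j)),\kappa(x_j)\big)_{1\leq j\leq n}$. By \eqref{expansion} and (G1), $\Xi_n$ determines $\PP_n(Z)$ up to boundedly many choices, and together with $x_0$ it determines $x_n$. Hence
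\[
H(\Xi_n)=I(\Xi_n;x_0)+H(\Xi_n\mid x_0)\geq H(\PP_n(Z))-O(1)+n\log\deg X.
\]
By (S3), $H(\PP_n(Z))$ grows linearly, and so $h(X)>\log\deg X$.
\end{proof}

\section{Digit expansions of small entropy}\label{sec-digits}

In this section we fix an admissible pair $(F,\lambda)$. For a stationary process $(\xi_j)_{j\in\Z}$ with values in a finite subset $A$ of $F$, we write
\[
W_n:=\sum_{j=0}^{n-1}\lambda^j\xi_j,\qquad Z_n:=\sum_{j=0}^\infty\lambda^j\xi_{n+j},\qquad Z:=Z_0=W_n+\lambda^nZ_n.
\]

\begin{thm}\label{digits}
There exists $\delta>0$, depending only on $(F,\lambda)$, with the following property. If $(\xi_j)$ is a factor of an i.i.d.\ process, takes finitely many values in $F$, and has entropy less than $\delta$, then $H(W_n\mid Z)=o(n)$.
\end{thm}

The idea is that at every small scale the tail $\lambda^nZ_n$ is usually confined to well-separated clusters. Any randomness of $W_n$ at that scale would then be visible in $Z$, but the total amount which is visible at scales below $r_n$ is only $o(n)$. We fix an integer $L$ such that $|\lambda|^{L-1}\leq1/12$.

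Our first lemma takes the place of a separation hypothesis. We say that an integer $m$ is \emph{$n$-active} if there are two possible values $w,w'$ of $W_n$ such that $r_{m+1}<|w-w'|\leq r_m$. We have no control on how large these integers are, but there are not many of them.

\begin{lemma}\label{active}
The number of $n$-active integers is $O(n)$.
\end{lemma}

\begin{proof}
Suppose that $m_1<\cdots<m_k$ are $n$-active and congruent modulo $L$, and let $d_1,\dots,d_k$ be corresponding differences. Then $|d_{i+1}|<|d_i|/12$, so the $2^k$ subset sums of the $d_i$ are distinct. Each has the form $\sum_{a\in A}aP_a(\lambda)$, where $P_a\in\Z[t]$ has degree less than $n$ and coefficients in $[-k,k]$.

In characteristic $p$ there are at most $p^n$ possibilities for $P_a(\lambda)$. In characteristic $0$, choose a positive integer $b$ such that $b\lambda$ is an algebraic integer. Then $b^nP_a(\lambda)$ is an integer of $\Q(\lambda)$ whose conjugates are all at most $ke^{O(n)}$ in modulus, and there are at most $(ke^n)^{O(1)}$ such integers. In both cases $2^k\leq(ke^n)^{O(1)}$, and hence $k=O(n)$.
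\end{proof}

To measure information at a single scale without boundary effects we add noise, as is done over $\R$ in \cite{bv}. Let $(\eta_j)_{j\in\Z}$ be i.i.d.\ and independent of everything else, with $\eta_j$ standard Gaussian if $F$ is $\R$ or $\C$, and uniform on the closed unit ball otherwise. Set $N_m:=\sum_{j\geq m}\lambda^j\eta_j$. Then $N_m$ is either Gaussian with standard deviation proportional to $r_m$, or uniform on the ball of radius $r_m$. For a bounded random variable $V$ with law $\mu$, the sequence $V$, $V+N_{m+1}$, $V+N_m$ is a Markov chain, and we define
\[
e_m(\mu):=I(V;V+N_{m+1}\mid V+N_m)=I(V;V+N_{m+1})-I(V;V+N_m).
\]
If $V$ lies in a ball of radius $O(r_m)$, then $I(V;V+N_m)=O(1)$.

\begin{lemma}\label{gap}
There are $\delta>0$ and $L'\in\N$, depending only on $(F,\lambda)$, with the following property. If $e_k(\mu)\leq\delta$ whenever $|k-m|\leq L'$, then there is a Borel set $G$ such that $\mu(G)\geq3/4$ and
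\begin{equation}\label{nogap}
z,z'\in G\text{ and }|z-z'|\leq r_{m-L}\ \Longrightarrow\ |z-z'|<r_{m+L}.
\end{equation}
\end{lemma}

\begin{proof}
By rescaling we may suppose that $m=0$. Choose $L'$ so large that $\Prob(|N_{L'}|\geq r_L/2)\leq1/100$, and that the laws of $N_{-L'}$ and $z+N_{-L'}$ are within $1/4$ of each other whenever $|z|\leq r_{-L}$. Take $\delta:=10^{-4}/L'$.

Set $U:=V+N_{-L'}$ and $U':=V+N_{L'}$. Let $U''$ be drawn from the conditional law of $U'$ given $U$, independently of $V$ given $U$. Since $I(V;U'\mid U)\leq2L'\delta$, Pinsker's inequality shows that the laws of $(V,U')$ and $(V,U'')$ are within $1/100$. Hence $\Prob(|U''-V|\geq r_L/2)\leq1/50$.

The law $\rho_z$ of $U''$ given $V=z$ is the image of the law of $z+N_{-L'}$ under a fixed Markov kernel. Let $G$ be the set of $z$ for which $\rho_z$ gives mass at least $3/4$ to the open ball of radius $r_L/2$ about $z$. Markov's inequality gives $\mu(G)\geq1-4/50$. If $z,z'\in G$ and $|z-z'|\leq r_{-L}$, then $\rho_z$ and $\rho_{z'}$ are within $1/4$. So $\rho_z$ gives the two balls masses at least $3/4$ and $1/2$, and the balls meet.
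\end{proof}

We now consider a \emph{block factor}, by which we mean a process of the form $\xi_j=f(\omega_{j-\ell},\dots,\omega_j)$, where the $\omega_j$ are i.i.d.\ and take finitely many values. We write $s_j:=(\omega_{j-\ell},\dots,\omega_{j-1})$, and $\mu_s$ for the law of $Z$ given $s_0=s$. Given $s_n=s$, the variables $W_n$ and $Z_n$ are independent and $Z_n$ has law $\mu_s$. The number $\alpha$ in the next lemma is a form of the projection entropy of Feng and Hu \cite{fh}.

\begin{lemma}\label{block}
Suppose that $(\xi_j)$ is a block factor, and set $\alpha:=I(\omega_0;Z\mid s_0)$.

\smallskip
\textnormal{(a)} For every $s$ we have $e_m(\mu_s)\to\alpha$ as $m\to\infty$, and $\alpha$ is at most the entropy of $(\xi_j)$.

\smallskip
\textnormal{(b)} For each grid we have $I(W_n;Z\mid\PP_n(W_n),s_n)=o(n)$.
\end{lemma}

\begin{proof}
For $k\in\Z$ we set
\[
g_k(s):=I(\omega_0;Z+N_{k+1}\mid Z+N_k,\ s_0=s)\geq0.
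\]
The sum over $k$ telescopes, and gives $\sum_k\E g_k(s_0)=\alpha$. Given $s_0$ and $\omega_0,\dots,\omega_{j-1}$, observing $Z+N_m$ is the same as observing $Z_j+\lambda^{-j}N_m$, and the process $(\lambda^{-j}N_m)_m$ has the same law as $(N_{m-j})_m$. So the chain rule, applied to $\omega_0,\omega_1,\dots$ in turn, gives
\[
e_m(\mu_s)=\sum_{j=0}^\infty\E\big(g_{m-j}(s_j)\mid s_0=s\big).
\]
The terms with $j<\ell$ tend to $0$ as $m\to\infty$. For $j\geq\ell$, $s_j$ is independent of $s_0$, so the other terms add up to $\sum_{k\leq m-\ell}\E g_k(s_0)$. Thus $e_m(\mu_s)\to\alpha$.

It follows that $I(Z;Z+N_n)=n\alpha+o(n)$. Given $\PP_n(W_n)$, the variable $Z$ lies in a ball of radius $O(r_n)$, and hence
\begin{equation}\label{lower}
H(\PP_n(W_n))\geq I(Z;Z+N_n)-O(1)=n\alpha-o(n).
\end{equation}
Since $W_n$ is a function of $\xi_0,\dots,\xi_{n-1}$, this finishes the proof of (a).

Another application of the chain rule gives
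\[
I(\omega_0,\dots,\omega_{n-1};Z\mid s_0)=\sum_{j=0}^{n-1}I(\omega_j;Z_j\mid s_j)=n\alpha,
\]
and so $I(W_n,s_n;Z)\leq n\alpha+O(1)$. On the other hand, $Z$ determines $\PP_n(W_n)$ up to boundedly many choices, so \eqref{lower} implies that $I(\PP_n(W_n),s_n;Z)\geq n\alpha-o(n)$. Subtracting gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{digits}]
We take $\delta$ from Lemma~\ref{gap}. Since $Z$ determines $\PP_n(W_n)$ up to boundedly many choices, it suffices to prove that
\[
\Delta_n(\xi):=H(W_n\mid\PP_n(W_n))=o(n).
\]

We first reduce to block factors. Up to a shift of indices, there are $A$-valued block factors $(\xi_j')$ which are jointly stationary with $(\xi_j)$ and for which $\epsilon:=H(\xi_0-\xi_0')$ is as small as we like. The entropy of $(\xi_j')$ exceeds that of $(\xi_j)$ by at most $\epsilon$. Once the differences $\xi_j-\xi_j'$ for $0\leq j<n$ are known, $W_n$ and $W_n'$ differ by a known constant, and so (G1) gives $\Delta_n(\xi)\leq\Delta_n(\xi')+n\epsilon+O(1)$. Thus we may suppose that $(\xi_j)$ is a block factor.

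Write $W:=W_n$ and $V:=\lambda^nZ_n$. Multiplying a random variable by $\lambda^n$ shifts the sequence $(e_k)$ by $n$. Since $\alpha<\delta$, Lemmas~\ref{gap} and~\ref{block}(a) give $m_0\geq L$, independent of $n$, with the following property: for each $m\geq n+m_0$ and each $s$ there is a set $G=G_{m,s}$ which satisfies \eqref{nogap} and $\Prob(V\in G\mid s_n=s)\geq3/4$.

For each grid we consider $I(\PP_{m+L}(W);Z\mid\PP_{m-L}(W),s_n)$, and we let $\beta_m$ be the sum of these numbers over the grids. The chain rule and Lemma~\ref{block}(b) give
\begin{equation}\label{betasum}
\sum_{m\geq n+m_0}\beta_m\leq2L\sum_{\text{grids}}I(W;Z\mid\PP_n(W),s_n)=o(n).
\end{equation}

Fix $m\geq n+m_0$ and a grid, and condition on $s_n=s$. Let $P$ be an atom of $\PP_{m-L}$. We call an atom $P'\subset P$ of $\PP_{m+L}$ \emph{typical} if it has positive probability, and the laws of $Z$ given $W\in P'$ and given $W\in P$ are at distance less than $1/4$. By Pinsker's inequality, the probability that $\PP_{m+L}(W)$ is not typical is at most
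\begin{equation}\label{atypical}
8\,I(\PP_{m+L}(W);Z\mid\PP_{m-L}(W),\ s_n=s).
\end{equation}
Let $G(P')$ be the union of the sets $w+G$, as $w$ runs over the possible values of $W$ in $P'$. Since $Z=W+V$ and $V$ is independent of $W$, every typical $P'$ satisfies
\[
\Prob(Z\in G(P')\mid W\in P)>\Prob(Z\in G(P')\mid W\in P')-1/4\geq1/2.
\]
So if $P'$ and $P''$ are typical atoms in $P$, then $G(P')$ meets $G(P'')$. This gives $w'\in P'$ and $w''\in P''$ whose difference is a difference of two points of $G$. Since $P$ has diameter at most $r_{m-L}$, \eqref{nogap} implies that $|w'-w''|<r_{m+L}$. Thus the union of the typical atoms in $P$ has diameter at most $3r_{m+L}\leq r_{m+1}$. It follows that, if $W^*$ is a conditionally independent copy of $W$ given $\PP_{m-L}(W)$, then $\Prob(|W-W^*|>r_{m+1})$ is at most twice \eqref{atypical}.

We now pass from atoms to balls. Let $\nu$ be the law of $W$ given $s_n$, and consider the random variables $b_k:=\nu(\{w:|w-W|\leq r_k\})$. By (G1), the atom $\PP_{m-L}(W)$ has $\nu$-measure at most $b_{m-L}$. By (G2), these atoms for the various grids cover the ball of radius $r_m$ about $W$. So adding our estimates over the grids and averaging over $s_n$ gives
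\[
\E\Big(\frac{b_m-b_{m+1}}{b_{m-L}}\Big)\leq16\beta_m.
\]
Since $b_{m+1}\geq\nu(\PP_{m+1}(W))$, we also have
\[
\E\Big(\frac{b_{m-L}}{b_{m+1}}\Big)\leq\E\sum_{P\in\PP_{m+1}}\nu\big(\{w:\operatorname{dist}(w,P)\leq r_{m-L}\}\big)\leq C,
\]
where $C$ comes from (G1). The inequality $\log(1+x)\leq\sqrt x$ and the Cauchy-Schwarz inequality now give
\[
\E\log(b_m/b_{m+1})\leq4\sqrt{C\beta_m}.
\]

The left-hand side vanishes unless $m$ is $n$-active, and $b_m=\nu(\{W\})$ for large $m$. So Lemma~\ref{active}, \eqref{betasum} and the Cauchy-Schwarz inequality imply that
\[
H(W\mid\PP_{n+m_0}(W),s_n)\leq\E\log\frac{b_{n+m_0}}{\nu(\{W\})}=\sum_{m\geq n+m_0}\E\log\frac{b_m}{b_{m+1}}\leq\sqrt{O(n)\,o(n)}.
\]
The first term differs from $\Delta_n(\xi)$ by $O(1)$, and hence $\Delta_n(\xi)=o(n)$.
\end{proof}

\begin{cor}\label{invertible}
Suppose that $Y$ is a system of finite entropy with a stable coordinate of type $(F,\lambda)$. Let $\nu$ be an invariant probability measure on $Y$ which is a factor of a two-sided Bernoulli shift and has entropy less than $\delta$. Then, with respect to $\nu$, $y$ is almost surely a function of $Ty$.
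\end{cor}

\begin{proof}
Let $(y_j)$ be a random backward orbit drawn from the natural extension of $\nu$. Theorem~\ref{digits} applies to the digits in \eqref{expansion}. The point $y_0$ determines $Z$, the pair $(y_0,W_n)$ determines $\zeta(y_n)$, and by (S2) it then determines $y_n$ up to $|K_{n_0}(Y)|$ choices. Hence
\[
nH(y_1\mid y_0)=H(y_n\mid y_0)\leq H(W_n\mid Z)+\log|K_{n_0}(Y)|=o(n),
\]
and $H(y_1\mid y_0)=0$.
\end{proof}

\section{Rigidity of cores}\label{sec-rigid}

For the classification of systems which are not exact, we need a version of Theorem~\ref{main}(c) which allows a parameter.

\begin{thm}\label{rigid}
Suppose that $Y$ is an exact system of finite entropy which has no nonzero steerable subsystem. Let $X$ be an exact system (of any entropy), and let $\Omega$ be a (possibly trivial) two-sided Bernoulli shift. Then every measurable equivariant map $\Phi:\Omega\times X\to Y$ has the form
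\[
\Phi(\omega,x)=\rho(x)+\tau(\omega)\ \text{ almost everywhere,}
\]
where $\rho:X\to Y$ is a continuous equivariant homomorphism and $\tau$ is measurable.
\end{thm}

We first prove this for small maps, for which $\rho$ turns out to be zero.

\begin{lemma}\label{small}
For $Y$ as in Theorem~\ref{rigid}, there exists $\epsilon>0$ with the following property. If $X$ and $\Omega$ are as in the theorem, and $\phi:\Omega\times X\to Y$ is a measurable equivariant map with $\|\phi\|<\epsilon$, then $\phi(\omega,x)$ is almost everywhere a function of $\omega$.
\end{lemma}

\begin{proof}
Proposition~\ref{coord} gives finitely many admissible pairs for $Y$, and we choose $\delta>0$ which works in Theorem~\ref{digits} for all of them. Applying (R4) at the point mass at $0$ gives $\epsilon>0$ such that every invariant measure $\nu$ on $Y$ with $\int|y|\,d\nu<2\epsilon$ has entropy less than $\delta$.

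We consider the equivariant map
\[
\psi(\omega,x,x'):=\phi(\omega,x)-\phi(\omega,x')
\]
on $\Omega\times X\times X$. Its law $\nu$ has entropy less than $\delta$. It is also a factor of $\Omega\times\widetilde X\times\widetilde X$, which is a Bernoulli shift by (R1). Since $T$ maps the support of $\nu$ onto itself, the closed subgroup $Y'$ generated by the support is a subsystem. We have to show that $Y'=0$.

Suppose that $p:Y'\to Y''$ is a quotient map, and that $y$ is almost surely a function of $Ty$ with respect to $p_*\nu$. We claim that $Y''=0$. Indeed, for each $n$ the map $p\circ\psi$ is a function of $T^n\circ p\circ\psi$, and hence is invariant under translation of $(x,x')$ by $K_n(X)\times K_n(X)$. The union of these groups is dense, and translation is continuous in measure, so $p\circ\psi$ depends only on $\omega$. The identity
\[
\psi(\omega,x,x')+\psi(\omega,x',x'')=\psi(\omega,x,x'')
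\]
then forces $p\circ\psi=0$. So $p$ vanishes on the support of $\nu$, and the claim follows.

Since $T$ is invertible on $Y'/Y'_e$, the claim shows that $Y'$ is exact. If $Y'$ were nonzero, then it would not be steerable, and by Proposition~\ref{coord} it would have a nonzero quotient $Y''$ with a stable coordinate of one of our types. Corollary~\ref{invertible} would apply to the image of $\nu$ in $Y''$, and this contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
By (R1), there is a factor map $a\mapsto(\omega(a),y(a))$ of the Bernoulli shift $[0,1]^{\Z}$ onto $\Omega\times X$. Let $\Omega'$ be the Bernoulli shift on triples $(a,a',u)$ of independent elements of $[0,1]^{\Z}$. For $t\in[0,1]$, we define $a^t\in[0,1]^{\Z}$ by taking $a^t_j=a'_j$ if $u_j<t$, and $a^t_j=a_j$ otherwise. Each $a^t$ has the same law as $a$, and
\[
\Phi_t\big((a,a',u),x\big):=\Phi\big(\omega(a^t),x+y(a^t)\big)
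\]
defines an equivariant map $\Phi_t:\Omega'\times X\to Y$.

The function $(a,x)\mapsto\Phi(\omega(a),x+y(a))$ can be approximated in measure by functions of $x$ and finitely many coordinates of $a$, and $a^t_j\not=a^{t'}_j$ has probability $|t-t'|$. So $\|\Phi_t-\Phi_{t'}\|\to0$ as $|t-t'|\to0$. By Lemma~\ref{small}, $\Phi_t-\Phi_{t'}$ does not depend on $x$ when $|t-t'|$ is small. Adding finitely many such differences shows that $\Phi_1-\Phi_0$ does not depend on $x$.

Since $a^0=a$ and $a^1=a'$ are independent, Fubini's theorem gives a measurable $f:X\to Y$ such that, for almost all $(\omega,y)$, the function $x\mapsto\Phi(\omega,x+y)-f(x)$ is almost everywhere constant. Comparing two values of $y$ shows that $f(\cdot+z)-f$ is almost everywhere constant for almost every $z\in X$. The set of such $z$ is a subgroup, and hence is all of $X$. The constant $\rho(z)$ is additive in $z$, and it is continuous because translation is continuous in measure. Then $f-\rho$ is translation invariant, and hence constant. So $\Phi(\omega,x)-\rho(x)$ is a function of $\omega$, and the equivariance of $\Phi$ implies that $\rho\circ T=T\circ\rho$.
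\end{proof}

\section{The classification}\label{sec-class}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{steer}(a) and Corollary~\ref{criterion}, the subsystems described in (a) are precisely the steerable ones. So Corollary~\ref{radical} gives (a), and shows that the exact system $X_c$ has no nonzero steerable subsystem. Part~(c) is now Theorem~\ref{rigid} with trivial $\Omega$.

For (b), we set $\Omega:=X/X_e$. This is an ergodic automorphism, so by (R1) it is a Bernoulli shift, and it is non-atomic unless it is trivial. In the nontrivial case we use a Borel section to write $X$ as a skew product $(\omega,x)\mapsto(T\omega,Tx+c(\omega))$ on $\Omega\times X_e$. We lift $c$ to a measurable map into the natural extension of $X_e$, which is an ergodic automorphism, apply (R2) there, and project the solution to $X_e$. This gives $u:\Omega\to X_e$ such that $u\circ T-Tu=c$, and then $(\omega,x)\mapsto(\omega,x-u(\omega))$ is an isomorphism onto the direct product. Together with Proposition~\ref{steer}(c), this gives
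\begin{equation}\label{product}
X\cong\Omega\times X_e\cong\Omega\times X_b\times X_c,
\end{equation}
and (b) follows from Proposition~\ref{steer}(a).

From \eqref{product} we get
\[
\deg X=\deg X_b\cdot\deg X_c\quad\text{and}\quad h(X)=h(\Omega)+\log\deg X_b+h(X_c).
\]
So the three invariants in (d) determine $\deg X_b$ and $h(\Omega)$. By (b) and Ornstein's theorem, they determine $X$ up to isomorphism.

Conversely, suppose that $X'$ is isomorphic to $X$. Then the entropies agree. So do the degrees, because the degree is the number of atoms of the conditional measures on the fibres of $T$. By \eqref{product}, there is an isomorphism $(\omega,x)\mapsto(\omega',x')$ of $\Omega\times X_e$ onto $\Omega'\times X'_e$, where $\Omega':=X'/X'_e$. It preserves the tail factors, so $\omega'$ is a function of $\omega$. We write $\bar x$ and $\bar x'$ for the images of $x$ and $x'$ in the cores.

Theorem~\ref{rigid} gives a continuous equivariant homomorphism $\rho:X_e\to X'_c$ such that $\bar x'=\rho(x)+\tau(\omega)$. The subsystem $\rho(X_b)$ is steerable, and hence is zero, so we can view $\rho$ as a homomorphism of $X_c$ into $X'_c$. In the same way we find $\rho':X'_c\to X_c$ such that $\bar x=\rho'(\bar x')+\tau'(\omega')$. Then $\bar x-\rho'(\rho(\bar x))$ is almost everywhere a function of $\omega$, and since it is a continuous homomorphism in $\bar x$, it vanishes. Thus $\rho'\circ\rho$ is the identity, and by symmetry so is $\rho\circ\rho'$. So $\rho$ is an algebraic conjugacy.
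\end{proof}

\section{Solenoids and totally disconnected groups}\label{sec-ex}

An exact system which equals its core is determined up to algebraic conjugacy by its measurable dynamics. On one-dimensional solenoids, every non-invertible system is either of this kind or one-sided Bernoulli.

\begin{cor}\label{rankone}
Suppose that $M$ is a subgroup of $\Q$, and that $\lambda=a/b$ is a nonzero fraction in lowest terms such that $\lambda M\subsetneq M$. Let $X(M,\lambda)$ be the dual system.

\smallskip
\textnormal{(a)} If $|\lambda|>1$ and $pM\not=M$ for every prime $p$ dividing $a$, then $X(M,\lambda)$ is isomorphic to the uniform one-sided Bernoulli shift on $|a|$ symbols.

\smallskip
\textnormal{(b)} Otherwise $X(M,\lambda)$ equals its core, and another such system $X(M',\lambda')$ is isomorphic to it if and only if $\lambda'=\lambda$ and $M'$ is a rational multiple of $M$.
\end{cor}

\begin{proof}
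We have $bM=M$, and there is a prime $p$ dividing $a$ such that $pM\not=M$. The $p$-adic valuation is bounded below on $M$, so $\bigcap_n\lambda^nM=0$, and $X:=X(M,\lambda)$ is exact. Its entropy is $\log\max\{|a|,|b|\}$ by Abramov's formula \cite{abr}. Its degree $|M/aM|$ is the largest divisor of $a$ composed of primes $p$ with $pM\not=M$. So $h(X)=\log\deg X$ precisely in case (a), and then $X_b=X$.

In case (b), $X_b$ is a proper subgroup, so its dual is a proper quotient of $M$, and hence is a union of finite submodules. Since $X_b$ is exact, it is zero. An isomorphic system $X(M',\lambda')$ has the same entropy and degree, so it is also in case (b), and the rest follows from Theorem~\ref{main}(d).
\end{proof}

Because the domain in Theorem~\ref{rigid} can have infinite entropy, we also get rigidity for some infinite-dimensional groups.

\begin{example}
Suppose that $M$ is a countable torsion-free abelian group, of any rank, such that $3M=M$ and $\bigcap_n2^nM=0$. Then $x\mapsto\frac23x$ is an exact endomorphism of $\widehat M$. Every nonzero $\chi\in M$ generates a submodule isomorphic to $\Z[1/3]$, and $X(\Z[1/3],2/3)$ equals its core. So if $M'$ is another such group and $\Phi:\widehat{M'}\to\widehat M$ is measurable and equivariant, then every $\chi\circ\Phi$ is a scalar multiple of a character, and $\Phi$ is affine. Thus the two maps $x\mapsto\frac23x$ are isomorphic if and only if the groups $M$ and $M'$ are.
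\end{example}

\begin{example}\label{doubling}
Let $\theta$ be an irrational element of the ring $\Z_2$ of $2$-adic integers, and set
\[
\Lambda_\theta:=\Z[1/2]+\Z[1/2]\theta\subset\Q_2\quad\text{and}\quad M_\theta:=\Lambda_\theta\cap\Z_2.
\]
The dual $X_\theta$ of the discrete group $M_\theta$ is a two-dimensional solenoid, and we take $Tx=2x$. This system is exact, and it has degree $2$ because $M_\theta/2M_\theta=\Z_2/2\Z_2$. Its natural extension is dual to $\Lambda_\theta\cong\Z[1/2]^2$, so it does not depend on $\theta$, and $h(X_\theta)=\log4$. A nonzero exact subsystem has degree $2$, so the quotient by it is exact of degree $1$, and is zero. Since $h(X_\theta)\not=\log\deg X_\theta$, it follows that $X_\theta$ equals its core.

By Theorem~\ref{main}, $X_\theta$ and $X_{\theta'}$ are isomorphic if and only if the groups $M_\theta$ and $M_{\theta'}$ are. A group isomorphism preserves divisibility by $2$, so it is a $2$-adic isometry, and hence is multiplication by a unit of $\Z_2$. Since $2\Lambda_\theta=\Lambda_\theta$, there is one if and only if $u\Lambda_\theta=\Lambda_{\theta'}$ for some nonzero $u\in\Q_2$. Thus
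\[
X_\theta\cong X_{\theta'}\ \Longleftrightarrow\ \theta'=\frac{a\theta+b}{c\theta+d}\ \text{ for some }\begin{pmatrix}a&b\\c&d\end{pmatrix}\in GL_2(\Z[1/2]).
\]
In particular the isomorphism classes are countable, and there are continuum many of them. A real-valued Borel function of $\theta$ which is constant on these classes is invariant under the ergodic map $\theta\mapsto\theta+1$, and hence is constant almost everywhere. So no numerical Borel invariant can play the role which entropy plays for automorphisms.
\end{example}

\begin{example}
We can repeat Example~\ref{doubling} with $\F_p[t]$, $t$ and $\F_p[[t]]$ in place of $\Z$, $2$ and $\Z_2$. For each $\theta\in\F_p[[t]]\setminus\F_p(t)$ this gives an exact endomorphism of degree $p$ of a totally disconnected group, whose natural extension is the full two-sided shift over $\F_p^2$. Each of these systems equals its core, and two of them are isomorphic if and only if their parameters lie in the same orbit of $GL_2(\F_p[t,t^{-1}])$.
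\end{example}

\end{document}
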